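\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\bD}{\mathbf D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bV}{\mathbf V}
\newcommand{\bet}{\beta_1^{(2)}}
\newcommand{\Creg}{\mathcal C_{reg}}
\newcommand{\Dreg}{\mathcal D_{reg}}

\begin{document}

\title[Bounded cohomology and the first $\ell^2$-Betti number]{Non-vanishing results for the bounded cohomology of groups with positive first $\ell^2$-Betti number}
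\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every countable group $\G$ with positive first $\ell^2$-Betti number satisfies $H^2_b(\G,\ell^2\G)\neq 0$, which answers a question of Monod and Shalom. In fact $H^2_b(\G,E)$ is infinite dimensional for $E=\R$, for $E=\ell^p\G$ with $1\leq p<\infty$, and for every unitary representation in which the maximal finite normal subgroup of $\G$ fixes a non-zero vector. It follows that every finitely presented group with positive first $\ell^2$-Betti number has an infinite dimensional space of homogeneous quasimorphisms. In particular, such a group is neither torsion nor uniformly perfect.
\end{abstract}

\maketitle

\section{Introduction}

By counting subwords, Brooks \cite{Br81} constructed non-trivial classes in the second bounded cohomology of the free groups. His construction was extended to hyperbolic groups by Epstein and Fujiwara \cite{EF97} and to mapping class groups by Bestvina and Fujiwara \cite{BF02}. Since then, a large second bounded cohomology has been regarded as a sign of negative curvature.

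In their work on orbit equivalence rigidity \cite{MS06}, Monod and Shalom made this point of view precise by introducing the class $\Creg$ of countable groups with $H^2_b(\G,\ell^2\G)\neq 0$. This class is invariant under measure equivalence, and products of its members satisfy strong rigidity theorems. It contains all non-elementary hyperbolic groups \cite{MS04,MMS04} and, more generally, all acylindrically hyperbolic groups \cite{Ha08,HO13}. For the latter, Bestvina, Bromberg and Fujiwara \cite{BBF16} obtained non-vanishing with coefficients in uniformly convex Banach spaces. All these constructions start from an action on a negatively curved space.

A second cohomological form of negative curvature is the positivity of the first $\ell^2$-Betti number $\bet(\G)$. It has similar consequences, such as primeness of the group factor \cite{Pe09} and, for weakly amenable groups, uniqueness of Cartan subalgebras \cite{PV14}. The parallel persists in recent work. For instance, proper proximality was proved for exact groups with $\bet>0$ in \cite{Di22} and, by different methods, for acylindrically hyperbolic groups in \cite{OTY26}. To treat the two kinds of groups together, Thom \cite{Th09} introduced a class $\Dreg$ defined by quasi-cocycles into the regular representation. It is contained in the class $NC_1$ studied by Chifan, Kida and Pant \cite{CKP14}.

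Monod and Shalom asked whether every group with $\bet(\G)>0$ belongs to $\Creg$ (see \cite[Section 7]{MS06} and \cite{Th09}). The closest earlier result we know is due to Osin \cite{Os15}, who proved that such a group is acylindrically hyperbolic if it is finitely presented and virtually surjects onto $\mathbb Z$. The general case cannot be reached in this way, because there are torsion groups with $\bet>0$ \cite{Os09}.

\subsection{Statements of main results}
In this paper we answer the question affirmatively. Denote by $EH^2_b$ the kernel of the comparison map from bounded to ordinary cohomology in degree two.

\begin{main}\label{A}
Every countable group $\G$ with $\bet(\G)>0$ belongs to $\Creg$. Moreover, $EH^2_b(\G,\ell^2\G)$ is an infinite dimensional vector space.
\end{main}

Thus one unbounded cocycle of a non-amenable group into its regular representation gives rise to many quasi-cocycles that are at infinite distance from every cocycle. The proof applies to a wide range of coefficients.

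\begin{definition}
An \emph{admissible $\G$-module} is a dual Banach space $E$, either separable or reflexive, on which $\G$ acts by weak$^*$ continuous linear isometries.
\end{definition}

The trivial module $\R$, all unitary representations, and the spaces $\ell^p\G$ with $1\leq p<\infty$ are admissible. Recall also that a group with $\bet>0$ has a maximal finite normal subgroup (see Proposition \ref{basic}).

\begin{main}\label{B}
Let $\G$ be a countable group with $\bet(\G)>0$ and let $K$ be its maximal finite normal subgroup. Then $H^2_b(\G,E)$ is infinite dimensional for every admissible $\G$-module $E$ with $E^K\neq 0$. In particular, $H^2_b(\G,\R)$ is infinite dimensional.
\end{main}

The condition on $E^K$ is necessary, since $H^2_b(\G,E)=0$ when $E^K=0$. Besides free products and surface groups, where the conclusion is familiar, the theorem covers:
\begin{enumerate}
\item[a)] all groups measure equivalent to a free product of two infinite groups, by \cite{Ga02};
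\item[b)] the finitely generated torsion groups with $\bet>0$ constructed in \cite{Os09};
\item[c)] the simple groups with $\bet>0$ constructed in \cite{OT13}.
\end{enumerate}

In \cite{CKP14} a quasi-cocycle, which is hard to analyze by itself, is combined with a resolution of the group into free or hyperbolic pieces. The structural input comes from the pieces, and a spectral gap argument relates it to the quasi-cocycle. A torsion group has no such pieces. Our proof resolves the cocycle along spanning trees. We view $\G$ as an electrical network and consider the cocycle given by unit currents. On finite subnetworks a current is an average of paths in spanning trees, and the same is true of the exterior product of two currents (Lemma \ref{kirchhoff}). In a tree, the exterior product of two sides of a triangle, evaluated on two edges with a common origin, vanishes unless that origin is the median of the triangle. Averaging gives bounded $2$-cocycles on $\G$ with values in $\ell^1\G$ (Theorem \ref{wedge}). The spectral gap of the regular representation allows us to make them harmonic, and then they are trivial in bounded cohomology only if they vanish identically. To exclude this we use that $L(\G/K)$ is a II$_1$ factor, which is one of the outputs of the deformation argument in \cite{CKP14}. The results on normalizers used in that paper are not needed here.

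Several ingredients are known. The median cocycle of a tree is due to Monod and Shalom \cite{MS04}. Lemma \ref{kirchhoff} is a classical extension of Kirchhoff's formula; see \cite{Ma76,Ly03}. Lemma \ref{harmonic} is a form of the double ergodicity principle of Burger and Monod \cite{BM02} and Kaimanovich \cite{Ka03}. Random forests were used as a substitute for free subgroups by Epstein and Monod \cite{EM09}, in their work on unitarizability. We include proofs of both lemmas.

The case of trivial coefficients has the following algebraic consequence.

\begin{maincor}\label{C}
Let $\G$ be a countable group with $\bet(\G)>0$. Assume that $\G$ is finitely presented, or only that $H^2(\G,\R)$ is finite dimensional. Then the space of homogeneous quasimorphisms on $\G$ modulo homomorphisms is infinite dimensional. In particular, stable commutator length does not vanish identically on $[\G,\G]$, and $\G$ is neither torsion nor uniformly perfect.
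\end{maincor}

For finitely presented groups that virtually surject onto $\mathbb Z$ this follows from \cite{Os15,BF02}. Corollary \ref{C} needs no assumption on finite index subgroups.

\subsection{Notations}
All groups are countable and $e$ denotes the identity. Functions and Banach spaces are real, and a complex Banach space is regarded as a real one. The group $\G$ acts on functions on $\G$ by $(gf)(x)=f(g^{-1}x)$. We write $E^K$ for the space of $K$-invariant vectors in $E$, and $L(\G)$ for the group von Neumann algebra. A group is \emph{icc} if all its non-trivial conjugacy classes are infinite.

A \emph{step distribution} on $\G$ is a symmetric probability measure $\mu$ with support $\G\setminus\{e\}$. Its Markov operator is
$$Pf(x)=\sum_{s\in\G}\mu(s)f(xs).$$
It commutes with the action of $\G$. A scalar or vector valued function $f$ is \emph{harmonic} if $Pf=f$. For a function of several variables, $P_i$ denotes $P$ applied in the $i$-th variable.

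\section{Some Preliminaries on Bounded Cohomology}

\subsection{Cocycles and quasi-cocycles}
We refer to \cite{Mo01} for the facts in this subsection. Let $\G$ act on a Banach space $E$ by linear isometries. Then $H^*(\G,E)$ is the cohomology of the complex of equivariant maps $\G^{n+1}\to E$ with the usual differential. In degree one this differential is
$$d\phi(x,y,z)=\phi(y,z)-\phi(x,z)+\phi(x,y).$$
The subcomplex of bounded maps defines $H^*_b(\G,E)$, and its inclusion induces the comparison map. An equivariant map $\phi:\G^2\to E$ has bounded differential exactly when $g\mapsto\phi(e,g)$ is a quasi-cocycle. Hence $EH^2_b(\G,E)$ is the space of quasi-cocycles modulo sums of cocycles and bounded maps. For $E=\R$ it is the space of homogeneous quasimorphisms modulo homomorphisms.

If $K\lhd\G$ is finite, inflation gives an isomorphism
\begin{equation}\label{inflation}
H^2_b(\G/K,E^K)\cong H^2_b(\G,E)
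\end{equation}
that is compatible with the comparison maps. If $E$ is an admissible $\G$-module, then $E^K$ is weak$^*$ closed and so is an admissible $\G/K$-module.

\subsection{Harmonic cocycles}
Reflexive spaces and separable dual spaces have the Radon--Nikod\'ym property. Therefore every uniformly bounded martingale with values in an admissible module converges in $L^1$ \cite[Chapters III and V]{DU77}.

\begin{lem}\label{harmonic}
Let $\mu$ be a step distribution on $\G$ and let $E$ be an admissible $\G$-module. Let $c:\G^3\to E$ be a bounded equivariant cocycle that is harmonic in each variable and satisfies $c(e,e,e)=0$. If $c$ represents zero in $H^2_b(\G,E)$, then $c=0$.
\end{lem}

\begin{proof}
Write $c=d\phi_0$ with $\phi_0$ bounded and equivariant, and put
$$\phi_n=\frac1{n^2}\sum_{0\leq k,l<n}P_1^kP_2^l\phi_0 .$$
The maps $\phi_n$ are equivariant and uniformly bounded, and $\|P_i\phi_n-\phi_n\|_\infty\leq 2\|\phi_0\|_\infty/n$ for $i=1,2$. Since $P$ fixes constant functions,
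$$d\phi_n=\frac1{n^3}\sum_{0\leq k,l,m<n}P_1^kP_2^lP_3^m c=c.$$
On uniformly bounded sets of maps, the operators $P_i$ and $d$ and the action of $\G$ are continuous for pointwise weak$^*$ convergence. So a cluster point $\phi$ of $(\phi_n)$ is bounded, equivariant, harmonic in both variables, and satisfies $d\phi=c$.

Let $s_1,s_2,\ldots$ be independent random elements with law $\mu$ and put $X_n=s_1\cdots s_n$. Then $M_n=\phi(X_n,e)$ is a uniformly bounded martingale, so $\EE\|M_{n+1}-M_n\|\to0$. By equivariance,
$$\|M_{n+1}-M_n\|=\|\phi(s_{n+1},X_n^{-1})-\phi(e,X_n^{-1})\|.$$
The element $X_n^{-1}$ is independent of $s_{n+1}$, and it has law $\mu^{*n}$ because $\mu$ is symmetric. Harmonicity in the second variable gives $\EE\,\phi(x,X_n^{-1})=\phi(x,e)$ for every $x\in\G$. By convexity of the norm we get
$$\sum_{s\in\G}\mu(s)\|\phi(s,e)-\phi(e,e)\|\leq \EE\|M_{n+1}-M_n\|\longrightarrow 0.$$
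Hence $\phi(s,e)=\phi(e,e)=c(e,e,e)=0$ for all $s\in\G$. By equivariance $\phi=0$, and so $c=0$.
\end{proof}

\section{Groups with Positive First $\ell^2$-Betti Number}

We first record the two facts about these groups that will be used.

\begin{prop}\label{basic}
The following hold for every countable group $\G$.
\begin{enumerate}
\item We have $\bet(\G)>0$ if and only if $\G$ is non-amenable and admits an unbounded cocycle into its regular representation.
\item If $\bet(\G)>0$, then $\G$ has a maximal finite normal subgroup $K$, the quotient $\G/K$ is icc, and $\bet(\G/K)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is proved in \cite{BV97} for finitely generated groups and in \cite[Section 2]{PT11} in general.

By \cite[Corollary 7.2]{CKP14}, a non-amenable group with an unbounded quasi-cocycle into a mixing representation weakly contained in the regular one has a finite normal subgroup $K$ with icc quotient. By (1) this applies to $\G$. (In the present case one can also use the vanishing theorem of \cite{CG86}.) An icc group has no non-trivial finite normal subgroup, so $K$ is maximal. Finally, $\bet(\G/K)=|K|\,\bet(\G)$.
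\end{proof}

\subsection{The Dirichlet space}
The material in the rest of this section is standard potential theory; see \cite{BV97,LP16}. Fix a step distribution $\mu$ on an infinite group $\G$, and put
$$\langle f,f'\rangle=\frac12\sum_{x,y\in\G}\mu(x^{-1}y)\,(f(y)-f(x))(f'(y)-f'(x)).$$
The functions with $\|f\|^2=\langle f,f\rangle<\infty$, taken modulo constants, form a Hilbert space $\bD$ on which $\G$ acts orthogonally. The maps $f\mapsto (\mu(s)/2)^{1/2}(f(\,\cdot\,s)-f)$, for $s\neq e$, together embed $\bD$ isometrically and equivariantly into a multiple of $\ell^2\G$. In particular, for $x\neq y$,
\begin{equation}\label{bessel}
\sum_{g\in\G}|f(gy)-f(gx)|^2\leq\frac{2\|f\|^2}{\mu(x^{-1}y)} .
\end{equation}
So for all $x,y\in\G$ there is a unique $v_{x,y}\in\bD$, called a \emph{dipole}, such that
$$\langle f,v_{x,y}\rangle=f(y)-f(x)\quad\text{for all }f\in\bD.$$
We have $gv_{x,y}=v_{gx,gy}$ and $v_{x,y}=v_{e,y}-v_{e,x}$. The linear span $\bV$ of the dipoles is dense in $\bD$, and it is spanned by the $v_{e,a}$ with $a\neq e$.

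\begin{lem}\label{maxprinciple}
Every element of $\bV$ is a bounded function.
\end{lem}

\begin{proof}
Let $v=v_{x,y}$, so that $v(y)-v(x)=\|v\|^2$. Let $\tilde v$ be the truncation of $v$ to the interval $[v(x),v(y)]$. Then $\|\tilde v\|\leq\|v\|$ and $\langle\tilde v,v\rangle=v(y)-v(x)=\|v\|^2$. Hence $\tilde v=v$ in $\bD$.
\end{proof}

\subsection{Spectral gap and harmonic functions}
By the Cauchy--Schwarz inequality, $Pf$ is defined for every $f\in\bD$, and $\|f-Pf\|_{\ell^2}^2\leq2\|f\|^2$. Also $\ell^2\G$ embeds continuously into $\bD$, and $\langle f,\delta_x\rangle=(f-Pf)(x)$. Thus the orthogonal complement $\bH$ of $\ell^2\G$ in $\bD$ consists exactly of the harmonic elements. Denote by $f\mapsto f^h$ the orthogonal projection onto $\bH$. The image $\bV^h$ of $\bV$ is dense in $\bH$.

\begin{lem}\label{royden}
Assume that $\G$ is non-amenable.
\begin{enumerate}
\item For every $f\in\bD$, the functions $P^nf$ converge pointwise to a representative of $f^h$, and this representative differs from $f$ by an element of $\ell^2\G$. In particular, the elements of $\bV^h$ are bounded functions.
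\item If $\bet(\G)>0$, then $\mu$ can be chosen so that $\bH\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Kesten's theorem, $P$ has norm less than $1$ on $\ell^2\G$. Hence $f-P^nf=\sum_{k<n}P^k(f-Pf)$ converges in $\ell^2\G$ to a function $\zeta$ with $\zeta-P\zeta=f-Pf$. So $f-\zeta$ is harmonic and represents $f^h$. The last assertion follows from Lemma \ref{maxprinciple}.

(2) Let $\rho$ be the right regular representation, $(\rho_g\zeta)(x)=\zeta(xg)$. By Proposition \ref{basic} there is an unbounded map $b:\G\to\ell^2\G$ with $b(gh)=b(g)+\rho_gb(h)$. The function $f(x)=b(x)(e)$ satisfies $f(xs)-f(x)=b(s)(x)$. Choose $\mu$ with $\sum_s\mu(s)\|b(s)\|_{\ell^2}^2<\infty$, so that $f\in\bD$. If $\bH=0$, then by (1) the function $f$ differs by a constant from some $\zeta\in\ell^2\G$. Then $b(s)=\rho_s\zeta-\zeta$ is bounded, a contradiction.
\end{proof}

\section{Bounded Cocycles Arising From Spanning Trees}

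For two functions $\alpha,\beta$ on a set and three points $x,y,z$ of that set, put
\begin{equation}\label{bracket}
\begin{split}
[\alpha,\beta](x,y,z)&=\det\begin{pmatrix}1&1&1\\ \alpha(x)&\alpha(y)&\alpha(z)\\ \beta(x)&\beta(y)&\beta(z)\end{pmatrix}\\
&=(\alpha(y)-\alpha(x))(\beta(z)-\beta(x))-(\beta(y)-\beta(x))(\alpha(z)-\alpha(x)).
\end{split}
\end{equation}
This expression is bilinear and alternating in $(\alpha,\beta)$, alternating in $(x,y,z)$, and unchanged when constants are added to $\alpha$ or $\beta$. Expanding along the first row gives
\begin{equation}\label{primitive}
[\alpha,\beta]=d(\alpha\wedge\beta),\quad\text{where }(\alpha\wedge\beta)(x,y)=\alpha(x)\beta(y)-\alpha(y)\beta(x).
\end{equation}
In particular $d[\alpha,\beta]=0$.

\subsection{Finite networks}
Consider the complete graph on a finite set $V$, with symmetric weights $w(x,y)>0$ for $x\neq y$. Define the inner product and the dipoles $v_{x,y}$ as before, with $w(x,y)$ in place of $\mu(x^{-1}y)$. Let $T$ be a random spanning tree of this graph, chosen with probability proportional to the product $w(T)$ of the weights of its edges.

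To an oriented edge $\epsilon=(a,b)$ we associate two functions on $V$ modulo constants. The first is $F_\epsilon=w(a,b)\,v_{a,b}$. The second, $F_\epsilon^T$, is zero if $\epsilon$ is not an edge of $T$. Otherwise it is the indicator of the component containing $b$ after $\epsilon$ is deleted from $T$.

\begin{lem}\label{kirchhoff}
If $\epsilon$ and $\epsilon'$ are distinct as unoriented edges, then
$$[F_\epsilon,F_{\epsilon'}]=\EE\,[F^T_\epsilon,F^T_{\epsilon'}].$$
\end{lem}

\begin{proof}
It suffices to evaluate at three distinct points $x,y,z$. Represent all functions by ones that vanish at $x$, that is, by vectors in $\R^{V\setminus\{x\}}$. Orient every edge, keeping the given orientations of $\epsilon$ and $\epsilon'$.

Let $D$ be the matrix of the map $f\mapsto(f(b)-f(a))_{(a,b)}$. Its rows are indexed by the edges and its columns by $V\setminus\{x\}$. Let $W$ be the diagonal matrix of weights. The inner product has matrix $L=D^*WD$, so $v_{a,b}=L^{-1}D^*\delta_{(a,b)}$. Hence $F=L^{-1}D^*W$ is the matrix whose column at an edge $\eta$ is $F_\eta$.

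For a set $T$ of $|V|-1$ edges, let a subscript $T$ denote restriction to the rows in $T$. Then $\det D_T=\pm1$ if $T$ is a spanning tree, and $\det D_T=0$ otherwise. For a spanning tree $T$, let $F^T$ be the matrix with columns $F_\eta^T$. Its columns indexed by $T$ form $D_T^{-1}$, and its other columns vanish.

Let $Z$ be any matrix of the same shape as $D$. The Cauchy--Binet formula gives
\begin{align*}
\det L\,\det(1+FZ)&=\det\big(D^*W(D+Z)\big)\\
&=\sum_Tw(T)\det D_T\,\det(D_T+Z_T)=\sum_Tw(T)\det(1+F^TZ),
\end{align*}
where the sums run over spanning trees. The case $Z=0$ shows that $\det L=\sum_Tw(T)$. Therefore
\begin{equation}\label{meandet}
\det(1+FZ)=\EE\det(1+F^TZ).
\end{equation}
Now let $Z$ have the entry $s$ at $(\epsilon,y)$, the entry $t$ at $(\epsilon',z)$, and zeros elsewhere. Then
$$\det(1+FZ)=(1+sF_\epsilon(y))(1+tF_{\epsilon'}(z))-st\,F_\epsilon(z)F_{\epsilon'}(y),$$
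and the coefficient of $st$ is $[F_\epsilon,F_{\epsilon'}](x,y,z)$. The same computation applies to $F^T$. Comparing the coefficients of $st$ in \eqref{meandet} proves the lemma.
\end{proof}

\begin{cor}\label{finite}
Let $U\subseteq V$. For each $g\in U$, let $\epsilon_g$ and $\epsilon_g'$ be two distinct oriented edges with origin $g$. Then for all $x,y,z\in V$,
$$\sum_{g\in U}\big|[F_{\epsilon_g},F_{\epsilon'_g}](x,y,z)\big|\leq1 .$$
\end{cor}

\begin{proof}
By Lemma \ref{kirchhoff} and the triangle inequality, it is enough to prove this for the functions $F^T_\epsilon$ of a fixed spanning tree $T$. The term at $g$ vanishes unless both edges belong to $T$. If they do, then $F^T_{\epsilon_g}$ and $F^T_{\epsilon'_g}$ are the indicators of two different components of $T\setminus\{g\}$. So the pair $(F^T_{\epsilon_g},F^T_{\epsilon'_g})$ takes only the values $(0,0)$, $(1,0)$ and $(0,1)$.

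The determinant \eqref{bracket} is $\pm1$ if this pair takes three different values at $x,y,z$, and is $0$ otherwise. In the first case no two of $x,y,z$ lie in the same component of $T\setminus\{g\}$, so $g$ lies on all three paths joining these points in $T$. Only one vertex, the median, has this property.
\end{proof}

\subsection{Passing to the group}
Let $\G$ again be an infinite group with a step distribution $\mu$. For $\alpha,\beta\in\bD$ define
$$c_{\alpha,\beta}:\G^3\to\R^\G,\qquad c_{\alpha,\beta}(x,y,z)(g)=[g\alpha,g\beta](x,y,z).$$
This is an alternating cocycle. It is equivariant because $[g\alpha,g\beta](hx,hy,hz)=[h^{-1}g\alpha,h^{-1}g\beta](x,y,z)$. The following estimate is the main step of the paper.

\begin{theorem}\label{wedge}
For all $a,b\in\G\setminus\{e\}$ and all $x,y,z\in\G$,
\begin{equation}\label{mainineq}
\sum_{g\in\G}\big|[v_{g,ga},v_{g,gb}](x,y,z)\big|\leq\frac1{\mu(a)\mu(b)} .
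\end{equation}
Consequently, $c_{\alpha,\beta}$ is a bounded map $\G^3\to\ell^1\G$ whenever $\alpha,\beta\in\bV$.
\end{theorem}

\begin{proof}
Let $V_n$ be an increasing sequence of finite sets with union $\G$. Give $V_n$ the weights $w(p,q)=\mu(p^{-1}q)$, and denote by $\|\cdot\|_n$ and $v^n_{p,q}$ the associated norm and dipoles. We first claim that for $p\neq q$ we have $v^n_{p,q}\to v_{p,q}$ pointwise, when all these functions are normalized to vanish at $p$.

Every function $f$ on $V_n$ satisfies $|f(q)-f(p)|^2\leq\|f\|_n^2/\mu(p^{-1}q)$. Hence $\|v^n_{p,q}\|_n^2\leq1/\mu(p^{-1}q)$. Consider the gradients $(r,r')\mapsto v^n_{p,q}(r')-v^n_{p,q}(r)$, extended by zero outside $V_n\times V_n$. They form a bounded sequence in the $\ell^2$-space of pairs $r\neq r'$ with weights $\mu(r^{-1}r')/2$. Weak convergence in this space implies pointwise convergence, so any weak cluster point is the gradient of some $v\in\bD$. For $f\in\bD$, the inner product of the $n$-th gradient with the gradient of $f$ equals $f(q)-f(p)$. Thus $\langle f,v\rangle=f(q)-f(p)$, which means that $v=v_{p,q}$. The claim follows.

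If $a=b$, the left side of \eqref{mainineq} is zero, so assume that $a\neq b$. Let $U\subset\G$ be finite, and take $n$ so large that $V_n$ contains $U\cup Ua\cup Ub\cup\{x,y,z\}$. Corollary \ref{finite}, applied with $\epsilon_g=(g,ga)$ and $\epsilon_g'=(g,gb)$, gives
$$\mu(a)\mu(b)\sum_{g\in U}\big|[v^n_{g,ga},v^n_{g,gb}](x,y,z)\big|\leq1.$$
Letting $n\to\infty$ and then taking the supremum over $U$, we obtain \eqref{mainineq}. The last assertion follows by bilinearity, since the $v_{e,a}$ span $\bV$ and $gv_{e,a}=v_{g,ga}$.
\end{proof}

\begin{cor}\label{harmwedge}
Assume that $\G$ is non-amenable. For all $\alpha,\beta\in\bV^h$, the map $c_{\alpha,\beta}$ is a bounded equivariant alternating cocycle $\G^3\to\ell^1\G$ that is harmonic in each variable.
\end{cor}

\begin{proof}
Write $\alpha=\alpha_0^h$ and $\beta=\beta_0^h$ with $\alpha_0,\beta_0\in\bV$. Let $C$ be the bound for $c_{\alpha_0,\beta_0}$ given by Theorem \ref{wedge}. The determinant \eqref{bracket} is linear in each column, and $P$ fixes constants and commutes with the action of $\G$. Hence
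$$c_{Pf,Pf'}=P_1P_2P_3\,c_{f,f'}\quad\text{for all }f,f'\in\bD.$$
By induction, all values of $c_{P^n\alpha_0,P^n\beta_0}$ have $\ell^1$-norm at most $C$. By Lemma \ref{royden} they converge coordinatewise to the values of $c_{\alpha,\beta}$, so Fatou's lemma gives the same bound for $c_{\alpha,\beta}$. Harmonicity can be checked coordinatewise. It holds because $1$, $g\alpha$ and $g\beta$ are harmonic.
\end{proof}

\section{Non-vanishing Results}

It remains to show that the cocycles of Corollary \ref{harmwedge} span an infinite dimensional space, even after a change of coefficients. This is where factoriality enters.

\begin{prop}\label{independent}
Let $\G$ be a non-amenable icc group and let $\mu$ be a step distribution with $\bH\neq0$. Let $\psi\in\ell^\infty\G$ be non-zero. Then the functions
$$c^\psi_{\alpha,\beta}:\G^3\to\R,\qquad c^\psi_{\alpha,\beta}=\sum_{g\in\G}\psi(g)\,[g\alpha,g\beta],\qquad\alpha,\beta\in\bV^h,$$
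span an infinite dimensional vector space.
\end{prop}

\begin{proof}
For $\alpha\in\bH$ we have $\langle g\alpha,v_{x,y}^h\rangle=\alpha(g^{-1}y)-\alpha(g^{-1}x)$. So by \eqref{bessel}, for every $u\in\bV^h$ there is a constant $C_u$ such that $\sum_g|\langle g\alpha,u\rangle|^2\leq C_u\|\alpha\|^2$ for all $\alpha\in\bH$. Therefore, for arbitrary $\alpha,\beta\in\bH$, the formula
$$\Omega_{\alpha,\beta}(u,u')=\sum_{g\in\G}\psi(g)\big(\langle g\alpha,u\rangle\langle g\beta,u'\rangle-\langle g\beta,u\rangle\langle g\alpha,u'\rangle\big)$$
defines a bilinear form on $\bV^h$. For fixed $u,u'$, its value depends continuously on $(\alpha,\beta)\in\bH\times\bH$. If $\alpha,\beta\in\bV^h$, then
$$\Omega_{\alpha,\beta}(v^h_{e,y},v^h_{e,z})=c^\psi_{\alpha,\beta}(e,y,z),$$
and these values determine $\Omega_{\alpha,\beta}$.

Assume that the proposition fails. Then the forms $\Omega_{\alpha,\beta}$ with $\alpha,\beta\in\bV^h$ span a finite dimensional space $\mathcal W$. A finite dimensional space of functions is closed under pointwise limits, and $\bV^h$ is dense in $\bH$. Hence
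\begin{equation}\label{allforms}
\Omega_{\alpha,\beta}\in\mathcal W\quad\text{for all }\alpha,\beta\in\bH.
\end{equation}

Since $\G$ is icc, $L(\G)$ is a II$_1$ factor. We use this twice. First, the complexification of $\bH$ is contained in a multiple of the regular representation, so it is a normal $L(\G)$-module and has no irreducible subrepresentation. The complexification of an irreducible orthogonal representation is a sum of at most two irreducible ones. So $\bH$ has no irreducible subrepresentation either. Splitting repeatedly, we find pairwise orthogonal, non-zero, closed invariant subspaces $\bH_1,\bH_1',\bH_2,\bH_2',\ldots$ of $\bH$.

Second, let $\mathbf K\subseteq\bH$ be any non-zero closed invariant subspace. Consider the closed span of the ranges of all bounded equivariant operators $\mathbf K\to\ell^2\G$. It is non-zero, because $\mathbf K$ embeds into a multiple of $\ell^2\G$. It is invariant under both left and right translations, so the projection onto its complexification is central in $L(\G)$. Hence this closed span is all of $\ell^2\G$.

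The bilinear form $(\zeta,\zeta')\mapsto\sum_g\psi(g)\zeta(g)\zeta'(g)$ on $\ell^2\G$ is bounded and non-zero. So for every $i$ there are bounded equivariant operators $S_i:\bH_i\to\ell^2\G$ and $S_i':\bH_i'\to\ell^2\G$, and vectors $u_i\in\bH_i$ and $u_i'\in\bH_i'$, such that
$$\sum_{g\in\G}\psi(g)\,(S_iu_i)(g)\,(S_i'u_i')(g)=1.$$
Extend $S_i$ and $S'_i$ to $\bH$ by zero on the orthogonal complements of their domains. Put $\alpha_i=S_i^*\delta_e$ and $\beta_i=(S_i')^*\delta_e$. By equivariance, $\langle g\alpha_i,u\rangle=(S_iu)(g)$ and $\langle g\beta_i,u\rangle=(S_i'u)(g)$ for all $u\in\bH$. Thus $\Omega_{\alpha_i,\beta_i}$ extends to a bounded form on $\bH$, and the extension satisfies
$$\Omega_{\alpha_i,\beta_i}(u_j,u_j')=\delta_{ij}.$$
These bounded forms are linearly independent, and so are their restrictions to the dense subspace $\bV^h$. This contradicts \eqref{allforms}.
\end{proof}

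\begin{proof}[\bf Proof of Theorem \ref{B}]
By Proposition \ref{basic} and \eqref{inflation}, we may replace $(\G,E)$ with $(\G/K,E^K)$. So we assume that $\G$ is icc and that $E\neq0$. Using Lemma \ref{royden}, choose a step distribution with $\bH\neq0$.

Fix a non-zero vector $\xi\in E$. The operator $\ell^1\G\to E$ that sends $\delta_g$ to $g\xi$ is bounded and equivariant. Hence, by Corollary \ref{harmwedge}, for $\alpha,\beta\in\bV^h$ the formula
$$c^\xi_{\alpha,\beta}(x,y,z)=\sum_{g\in\G}[g\alpha,g\beta](x,y,z)\,g\xi$$
defines a bounded equivariant alternating cocycle $\G^3\to E$ that is harmonic in each variable. Let $\mathcal Z_\xi$ be the linear span of these cocycles. By Lemma \ref{harmonic}, the natural map $\mathcal Z_\xi\to H^2_b(\G,E)$ is injective.

Choose $\omega\in E^*$ with $\omega(\xi)\neq0$, and put $\psi(g)=\omega(g\xi)$. Then $\psi$ is bounded and non-zero, and $\omega\circ c^\xi_{\alpha,\beta}=c^\psi_{\alpha,\beta}$. By Proposition \ref{independent}, the space $\mathcal Z_\xi$ is infinite dimensional.
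\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{A}]
Since $(\ell^2\G)^K\cong\ell^2(\G/K)$, we may again assume that $\G$ is icc. Apply the previous proof with $E=\ell^2\G$ and $\xi=\delta_e$. It shows that the classes of the cocycles $c_{\alpha,\beta}$, for $\alpha,\beta\in\bV^h$, span an infinite dimensional subspace of $H^2_b(\G,\ell^2\G)$. It remains to check that they vanish in ordinary cohomology.

By Lemma \ref{royden}, we can represent $\alpha$ and $\beta$ by bounded functions. Define $q(x,y)(g)=(g\alpha\wedge g\beta)(x,y)$. Then
$$q(x,y)(g)=\alpha(g^{-1}x)\big(\beta(g^{-1}y)-\beta(g^{-1}x)\big)-\beta(g^{-1}x)\big(\alpha(g^{-1}y)-\alpha(g^{-1}x)\big),$$
which is square summable in $g$ by \eqref{bessel}. So $q$ is an equivariant map $\G^2\to\ell^2\G$, and $dq=c_{\alpha,\beta}$ by \eqref{primitive}.
\end{proof}

\subsection{Applications to group theory}

\begin{proof}[\bf Proof of Corollary \ref{C}]
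If $\G$ is finitely presented, then $H^2(\G,\R)$ is finite dimensional. By Theorem \ref{B}, $H^2_b(\G,\R)$ is infinite dimensional. So the kernel $EH^2_b(\G,\R)$ of the comparison map is infinite dimensional, which is the first assertion. By Bavard's theorem \cite{Ba91}, this kernel is zero if and only if stable commutator length vanishes identically on $[\G,\G]$. The latter holds in torsion groups and in uniformly perfect groups.
\end{proof}

Read in the other direction, the corollary says that a torsion group or a uniformly perfect group with $\bet>0$ has infinite dimensional $H^2(\G,\R)$. In particular, every finitely presented torsion group has vanishing first $\ell^2$-Betti number.

Theorem \ref{A} also shows that Thom's class $\Dreg$ is contained in $\Creg$. More precisely, we have the following.

\begin{cor}
A non-amenable group $\G$ admits an unbounded quasi-cocycle into $\ell^2\G$ if and only if $EH^2_b(\G,\ell^2\G)\neq0$.
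\end{cor}

\begin{proof}
A quasi-cocycle that represents a non-zero class is unbounded. Conversely, let $q$ be an unbounded quasi-cocycle. If its class is non-zero, we are done. Otherwise $q$ is at bounded distance from a cocycle, which must be unbounded. Then $\bet(\G)>0$ by Proposition \ref{basic}, and Theorem \ref{A} applies.
\end{proof}

\subsection{Further questions}
Corollary \ref{C} is evidence for a positive answer to the question, left open in \cite{Os15}, of whether every finitely presented group with $\bet>0$ is acylindrically hyperbolic. Our argument does not settle that question. It also uses the regular representation in an essential way, since the spanning trees come from viewing a cocycle as the gradient of a function on the group. We do not know whether there is an analogue for the other representations allowed in the definition of $NC_1$.

\begin{question}
Let $\G$ be a non-amenable group with an unbounded cocycle into a mixing representation that is weakly contained in the regular representation. Does $\G$ belong to $\Creg$?
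\end{question}

\end{document}
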